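# On MMSE Crossing Points and the Near-Extremizers of the Entropy Power Inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Only Gaussian vectors achieve equality in Shannon's entropy power inequality (EPI), but near-equality does not force a vector to be close to a Gaussian in Wasserstein distance. This paper shows that it forces the vector to be close to a Gaussian mixture of small entropy. If two independent vectors have normalized EPI deficit $\bar\delta$, then after a common linear map each is within squared Wasserstein distance $C\bar\delta$ of a standard Gaussian plus an independent discrete vector of entropy at most $C\bar\delta$. The constant $C$ is universal, $\bar\delta$ need not be small, and only finite second moments and entropies are assumed.

The proof compares the minimum mean-square error (MMSE) matrix of the input with that of a Gaussian input, in three phases: i) At a single noise scale, their difference is bounded by the rate at which the deficit changes. ii) The matrix "single crossing point" property gives a path of noise covariances along which these bounds add up. iii) The resulting estimate is converted into a mixture.

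The last phase also answers a question of Eldan, Lehec and Shenfeld on the stability of the Gaussian logarithmic Sobolev inequality.

## I. Introduction

This paper studies independent random vectors $X,Y\in\mathbb R^n$ with finite second moments and finite differential entropies. For $\lambda\in(0,1)$, the EPI [1], [2] states that the deficit

$$\delta=h\big(\sqrt\lambda X+\sqrt{1-\lambda}\,Y\big)-\lambda h(X)-(1-\lambda)h(Y)\tag{1}$$

is nonnegative. It vanishes exactly when $X$ and $Y$ are Gaussian with a common covariance. The stability problem asks what a bound on $\delta$ implies about $X$ and $Y$. We write $\bar\delta=\delta/(\lambda(1-\lambda))$.

Qualitative stability goes back to Carlen and Soffer [3]. Quantitative bounds were obtained under a Poincaré inequality or log-concavity by Ball, Barthe and Naor [4], Ball and Nguyen [5], Courtade, Fathi and Pananjady [6], and Eldan and Mikulincer [7]. Some such assumption is needed for their conclusions: [6] gives unit-variance variables whose deficit tends to zero while their Wasserstein distance from the Gaussians does not. Recently, El Fartass, Gavalakis and Kontoyiannis [8] proved stability in $L^1$ without moment assumptions. A bounded distance such as $L^1$ says nothing in the range $1\ll\delta\ll n$, which is the relevant one when $n$ is a blocklength.

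The Gaussian logarithmic Sobolev inequality (LSI) has a similar history. It is stable, uniformly in $n$, in a bounded distance [9]. Eldan, Lehec and Shenfeld [10] showed that Gaussian mixtures rule out Wasserstein stability, and asked whether they are the only obstruction. Let $\gamma$ be the standard Gaussian law and $\delta_{\rm LS}(\mu)$ the LSI deficit of a law $\mu$. Their question is whether there is always a discrete law $p$ with

$$H(p)\le C\delta_{\rm LS}(\mu),\qquad W_2^2(\mu,p*\gamma)\le C\delta_{\rm LS}(\mu)\tag{2}$$

for a universal $C$. They proved $W_2^3(\mu,p*\gamma)\le C\sqrt n\,\delta_{\rm LS}(\mu)$ for some $p$, with no bound on its entropy.

We prove (2), and we prove the corresponding statement for the EPI. The EPI case is harder, since neither summand is Gaussian and no reference covariance is given. Both results use the following notion.

**Definition 1.** A random vector $\xi$ is an *$\eta$-near mixture* if it can be coupled with a discrete vector $U$ and standard Gaussian vectors $G,Z$, with $G$ independent of $U$ and $Z$ independent of $\xi$, so that

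$$H(U)\le\eta,\qquad \mathsf E|\xi-U-G|^2\le\eta,\qquad D\big(\xi+Z\,\big\|\,\mathcal N(U,2I)\,\big|\,U\big)\le\eta .$$

The main result, Theorem 4, gives a matrix $\Sigma_*\succ0$ such that **$\Sigma_*^{-1/2}X$ and $\Sigma_*^{-1/2}Y$ are both $C\bar\delta$-near mixtures**. To our knowledge, no dimension-free description of general pairs with a large deficit was known before.

Our tool is the "single crossing point" property of Guo, Wu, Shamai and Verdú [11], in the matrix form of Bustin, Payaró, Palomar and Shamai [12]. The method of [12] matches a Gaussian input to an arbitrary one, follows their MMSE matrices along a monotone path of channels, and integrates using the I-MMSE relationship [13]. Here the input itself determines the path, and the deficit bounds the size of the MMSE difference along it. The closest earlier idea is in [7], where the deficit controls fluctuations of the posterior covariance. That bound grows only linearly in large fluctuations, whereas we need their square.

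Section II collects preliminaries. Sections III, IV and V carry out the three phases, and Section V also contains the applications.

*Notation:* Logarithms are natural. $H$ is Shannon entropy, $D(\cdot\|\cdot|U)$ is conditional relative entropy, and $W_2$ is the quadratic Wasserstein distance. We use $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Frobenius norm, and $\preceq$ for the semidefinite order. $\mathsf Df(R)[B]$ is the derivative of $f$ at $R$ in the direction $B$. The relation $x\lesssim y$ means $x\le Cy$ for a universal $C$. Constants are not optimized.

## II. The Matched Gaussian: Definitions and Preliminaries

Let $\xi$ have a finite second moment. For $R\succ0$, put $\xi_R=\xi+Z_R$ with independent noise $Z_R\sim\mathcal N(0,R)$. A scalar argument $u$ stands for $R=uI$. Let $\rho_R^\xi$ and $\Gamma_R^\xi$ be the gradient and Hessian of the log-density of $\xi_R$, evaluated at $\xi_R$ unless stated otherwise. Then

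$$\mathsf E[\xi|\xi_R]=\xi_R+R\rho_R^\xi,\qquad \operatorname{Cov}(\xi|\xi_R)=R+R\,\Gamma_R^\xi R.\tag{3}$$

Thus $\rho$ and $\Gamma$ are given by conditional moments of $Z_R$, and have moments of all orders. The Fisher information matrix $J^\xi(R)=\mathsf E\rho\rho^{\mathsf T}=-\mathsf E\Gamma$ satisfies

$$(\operatorname{Cov}\xi+R)^{-1}\preceq J^\xi(R)\preceq R^{-1}.\tag{4}$$

The entropy and the Fisher matrix are continuously differentiable in $R$, with [14], [15]

$$\mathsf Dh(\xi_R)[B]=\tfrac12\operatorname{Tr}\big(BJ^\xi(R)\big),\qquad \mathsf DJ^\xi(R)[B]=-\mathsf E[\Gamma_R^\xi B\,\Gamma_R^\xi].\tag{5}$$

Let $\Phi^\xi_s=\operatorname{Cov}(\xi|\xi_{1/s})$ be the posterior covariance at signal-to-noise ratio $s$. In these terms (5) reads

$$\frac{d}{ds}I(\xi;\xi_{1/s})=\tfrac12\operatorname{Tr}\mathsf E\Phi^\xi_s,\qquad \frac{d}{ds}\operatorname{Tr}\mathsf E\Phi^\xi_s=-\mathsf E\|\Phi^\xi_s\|^2.\tag{6}$$

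Put $a=\sqrt\lambda$, $b=\sqrt{1-\lambda}$ and $S_R=aX_R+bY_R$, with independent noises. Let $\delta(R)$ be the deficit (1) of the pair $(X_R,Y_R)$. The score of $S_R$ is $\mathsf E[a\rho^X_R+b\rho^Y_R|S_R]$ [2], so (5) gives

$$\mathsf D\delta(R)[B]=-\tfrac12\operatorname{Tr}\big(B\Delta(R)\big),\qquad \Delta(R)=\mathsf E\operatorname{Cov}\big(a\rho_R^X+b\rho_R^Y\,\big|\,S_R\big)\succeq0.\tag{7}$$

Under a second moment assumption $h(\xi_u)\to h(\xi)$ as $u\to0$. Hence

$$0\le\delta(R)\le\delta\quad\text{for all }R\succ0.\tag{8}$$

Define the *matched covariance*

$$\Sigma(R)=J^X(R)^{-1}-R .$$

By (3), the input $\mathcal N(0,\Sigma(R))$ has the same MMSE matrix as $X$ at noise covariance $R$. The next lemma is the single crossing point property of [12], written for arbitrary noise covariances. A Fisher information form also appears in [16].

**Lemma 1.** We have $0\preceq\Sigma(R)\preceq\operatorname{Cov}X$ and, with $J=J^X(R)$ and $\Gamma=\Gamma_R^X$,

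$$\mathsf D\Sigma(R)[B]=J^{-1}\,\mathsf E[(\Gamma+J)B(\Gamma+J)]\,J^{-1}.\tag{9}$$

Consequently $\Sigma(\cdot)$ is nondecreasing, and

$$J^X(R')\succeq(\Sigma(R)+R')^{-1}\quad\text{whenever }0\prec R'\preceq R.\tag{10}$$

*Proof:* The bounds follow from (4), and (9) follows from (5) and $\mathsf E\Gamma=-J$. The right side of (9) is positive semidefinite when $B$ is. ∎

For $\Sigma\succeq0$ and $K=\Sigma+R$, the LSI deficit of $\xi_R$ relative to $\mathcal N(0,K)$ is

$$\varepsilon^\xi(R,\Sigma)=h(\xi_R)-\tfrac12\log\det(2\pi eK)+\tfrac12\big(\operatorname{Tr}(KJ^\xi(R))-n\big).\tag{11}$$

**Lemma 2.** We have $0\le\varepsilon^\xi(R,\Sigma)\le\frac12\operatorname{Tr}\big(R^{-1}(\operatorname{Cov}\xi+\Sigma)\big)$, and

$$\begin{aligned}\mathsf D_R\,\varepsilon^\xi[B]&=-\tfrac12\mathsf E\operatorname{Tr}\big[K(\Gamma^\xi_R+K^{-1})B(\Gamma^\xi_R+K^{-1})\big],\\ \mathsf D_\Sigma\,\varepsilon^\xi[B]&=\tfrac12\operatorname{Tr}\big[B(J^\xi(R)-K^{-1})\big].\end{aligned}\tag{12}$$

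In particular $\varepsilon^\xi$ is nonincreasing in $R$, and

$$\varepsilon^\xi(uI,I)=\frac12\int_u^\infty(1+q)\,\mathsf E\Big\|\Gamma_q^\xi+\frac{I}{1+q}\Big\|^2dq.\tag{13}$$

*Proof:* See Appendix A.

Finally, we measure the distance of $\xi$ from a standard Gaussian input by

$$\mathcal D(\xi)=\int_0^\infty\min(1,s)\,\mathsf E\Big\|\Phi_s^\xi-\frac I{1+s}\Big\|^2ds=\int_0^\infty\min(q,q^2)\,\mathsf E\Big\|\Gamma_q^\xi+\frac I{1+q}\Big\|^2dq.\tag{14}$$

The two integrals agree by (3), with $q=1/s$.

## III. A Single Scale: Comparing with the Matched Gaussian

A Gaussian vector of covariance $K$ has the constant log-density Hessian $-K^{-1}$. The next theorem shows that $\Delta$ controls how far the Hessians of both inputs are from that of the Gaussian matched to $X$. It uses only finite second moments.

**Theorem 1.** Let $R\succ0$, $\Sigma=\Sigma(R)$ and $K_u=\Sigma+uR$. Let $B\succeq0$ be a linear combination of $R$ and $\Sigma$. Then, for $\xi\in\{X,Y\}$,

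$$\int_{1/2}^1\mathsf E\operatorname{Tr}\big[R(\Gamma^\xi_{uR}+K_u^{-1})B(\Gamma^\xi_{uR}+K_u^{-1})\big]\,du\lesssim\frac1{\lambda(1-\lambda)}\int_0^1u\operatorname{Tr}\big(B\Delta(uR)\big)\,du.\tag{15}$$

*Proof:* Both sides are invariant under a linear change of variables, so assume $R=I$. Then $B$ is a nonnegative combination of matrices $vv^{\mathsf T}$ with $v$ a unit eigenvector of $\Sigma$. It suffices to prove (15) with $vv^{\mathsf T}$ in place of $B$. Let $\sigma\ge0$ be the eigenvalue of $v$, and define

$$c_u^\xi(x)=v^{\mathsf T}\big(x+(\sigma+u)\rho_u^\xi(x)\big),\qquad\text{so that}\qquad\nabla c_u^\xi=(\sigma+u)(\Gamma_u^\xi+K_u^{-1})v .$$

Put $\psi_\xi(u)=\mathsf E|\nabla c_u^\xi|^2$ and $\mu_\xi(u)=|\mathsf E\nabla c_u^\xi|^2$. Since $\mathsf E[\xi_u\rho_u^{\mathsf T}]=-I$,

$$\mathsf E(c_u^\xi)^2=\mathsf E(v^{\mathsf T}\xi)^2-\sigma+(\sigma+u)^2\,v^{\mathsf T}\big(J^\xi(u)-K_u^{-1}\big)v.\tag{16}$$

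Differentiating with (5) gives

$$\frac d{du}\mathsf E(c_u^\xi)^2=-1+2(\sigma+u)v^{\mathsf T}J^\xi(u)v-(\sigma+u)^2\mathsf E|\Gamma^\xi_uv|^2=-\psi_\xi(u).\tag{17}$$

The main step is the following lemma. It rests on the Hermite spectral gap that Brown [17] used to prove the central limit theorem. Here the gap is applied to a fraction of the noise, after the rest of one summand has been revealed.

**Lemma 3.** Let $0<\theta\le1$, $u>0$ and

$$\omega(u)=\frac{(\sigma+u)^2\,v^{\mathsf T}\Delta(u)v}{\theta\lambda(1-\lambda)u}.$$

Let $\bar\psi_X(u)$ be the average of $\psi_X(\tau u)$ over $\tau\in[1,1+\theta(1-\lambda)]$. Then

$$\sqrt{\bar\psi_X(u)}\le\sqrt{\omega(u)}+\sqrt{\tfrac12\big(\psi_Y(u)-\mu_Y(u)\big)}+\sqrt{\mu_Y(u)}.\tag{18}$$

The same holds with $(X,\lambda)$ and $(Y,1-\lambda)$ exchanged.

*Proof:* See Appendix B.

We next use the single crossing point property to bound $\mu_X$. Let $Q_u=J^X(u)-K_u^{-1}$. Then $Q_1=0$, and $0\preceq Q_u\preceq I/u$ for $u\le1$ by (10) and (4). By (16) and (17),

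$$\mu_X(u)=(\sigma+u)^2v^{\mathsf T}Q_u^2v\le\frac{(\sigma+u)^2}{u}\,v^{\mathsf T}Q_uv=\frac1u\int_u^1\psi_X(q)\,dq.\tag{19}$$

Fix $k=400$ and $\theta=10^{-4}$, and put

$$\Omega=\int_0^1u^k\omega(u)\,du,\qquad\Psi_\xi=\int_0^1u^k\psi_\xi(u)\,du=k\int_0^1u^{k-1}\int_u^1\psi_\xi(q)\,dq\,du .$$

Each $\Psi_\xi$ is finite, because $\int_u^1\psi_\xi=O(1/u)$ by (16), (17) and (4). By (19), $\int_0^1u^k\mu_X\le\Psi_X/k$. The substitution $q=\tau u$ gives

$$\int_0^1u^k\bar\psi_\xi(u)\,du\ge\alpha^2\Psi_\xi,\qquad\alpha^2=(1+\theta)^{-k-1}>0.96 .$$

By the Cauchy–Schwarz inequality, the last two terms of (18) sum to at most $\sqrt{3\psi_Y(u)/2}$. Taking norms in $L^2((0,1),u^kdu)$ in (18) and in its exchanged version, we obtain

$$\alpha\sqrt{\Psi_X}\le\sqrt\Omega+\sqrt{\tfrac32}\sqrt{\Psi_Y},\qquad \alpha\sqrt{\Psi_Y}\le\sqrt\Omega+\Big(\tfrac1{\sqrt2}+\tfrac1{20}\Big)\sqrt{\Psi_X}.$$

Since $\sqrt{3/2}\,(1/\sqrt2+1/20)<0.93<\alpha^2$, it follows that $\Psi_X+\Psi_Y\lesssim\Omega$. Finally,

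$$\Psi_\xi\ge2^{-k-2}(\sigma+1)^2\int_{1/2}^1\mathsf E\big|(\Gamma^\xi_u+K_u^{-1})v\big|^2du,\qquad\Omega\le\frac{(\sigma+1)^2}{\theta\lambda(1-\lambda)}\int_0^1u\,v^{\mathsf T}\Delta(u)v\,du .$$

Dividing by $(\sigma+1)^2$ completes the proof. ∎

## IV. All Scales: A Path to the Crossing Point

We now look for the covariance of the Gaussian part of $X$. Starting from very large noise, we reduce the noise in those directions where it still exceeds the matched covariance, until the two are equal.

**Theorem 2.** There is a matrix $0\prec\Sigma_*\preceq\operatorname{Cov}X$ with $\Sigma(\Sigma_*)=\Sigma_*$ such that

$$\mathcal D(\Sigma_*^{-1/2}X)+\mathcal D(\Sigma_*^{-1/2}Y)\lesssim\bar\delta .$$

*Proof:* If $\delta=0$, then $\Delta\equiv0$. Theorem 1 with $B=R=I$ then shows that $X$ and $Y$ are Gaussian with covariance $\Sigma(I)$, and the claim follows. Assume $\delta>0$.

*1) The path.* Consider

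$$\dot R=\Sigma(R)-R,\qquad R(0)=r_0I\succeq\operatorname{Cov}X,\tag{20}$$

and write $\Sigma_t=\Sigma(R(t))$ and $B(t)=R(t)-\Sigma_t=-\dot R(t)$. Then $B(0)\succeq0$ and

$$\frac d{dt}(e^tB)=\mathsf D\Sigma(R)[e^tB].$$

The linear map (9) preserves positive semidefiniteness, so Picard iteration gives $B(t)\succeq0$. Also $R(t)\succeq e^{-t}R(0)$, because $\Sigma_t\succeq0$. Therefore the solution exists for all $t\ge0$, both $R(t)$ and $\Sigma_t$ are nonincreasing, and $\Sigma_t\preceq R(t)$. Both converge, and by (20) they have the same limit. Call it $\Sigma_*$.

*2) The deficits along the path.* For $u\in[\frac12,1]$, put $K_u=\Sigma_t+uR(t)$ and $\varepsilon_u^\xi(t)=\varepsilon^\xi(uR(t),\Sigma_t)$. By Lemma 2 we may choose $r_0$ so large that $\varepsilon^\xi_u(0)\le\bar\delta$ for all such $u$ and both $\xi$.

Let $g^\xi(t,u)$ be the integrand on the left of (15), for $R=R(t)$ and $B=B(t)$. For each fixed $u\in(0,1]$, (7) and (8) give

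$$\int_0^\infty u\operatorname{Tr}\big(B(t)\Delta(uR(t))\big)\,dt\le2\delta .$$

Since $B(t)=R(t)-\Sigma_t$, Theorem 1 applies at every $t$. Hence

$$\int_0^\infty\!\!\int_{1/2}^1g^\xi(t,u)\,du\,dt\lesssim\bar\delta.\tag{21}$$

By (12) and $K_u\preceq2R(t)$,

$$\frac d{dt}\varepsilon_u^\xi(t)\le g^\xi(t,u)+\tfrac12\operatorname{Tr}\big[(-\dot\Sigma_t)\big(K_u^{-1}-J^\xi(uR(t))\big)\big].\tag{22}$$

For $\xi=X$ the last term is nonpositive by (10). We integrate in $t$, use $\varepsilon_1^X(t)\le\varepsilon_u^X(t)$ from Lemma 2, and average over $u$. By (21), this gives $\varepsilon_1^X(t)\lesssim\bar\delta$.

For $\xi=Y$, the last term of (22) is at most $\operatorname{Tr}(-\dot\Sigma_tK_1^{-1})$, because $K_u\succeq K_1/2$. Since $K_1^{-1}=J^X(R(t))$, comparing (9) with (12) shows that this trace equals $2\frac d{dt}\varepsilon_1^X(t)$. Its integral up to time $t$ is therefore at most $2\varepsilon_1^X(t)\lesssim\bar\delta$. Repeating the argument for $Y$, we conclude that

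$$\varepsilon^\xi(R(t),\Sigma_t)\lesssim\bar\delta\qquad\text{for all }t\ge0,\ \xi\in\{X,Y\}.\tag{23}$$

*3) The limit.* By (11), (23) and $K_1\preceq2R(t)$,

$$h(X)\le h(X_{R(t)})\le C\bar\delta+\tfrac12\log\det\big(4\pi eR(t)\big).$$

Thus $\Sigma_*\succ0$, and $\Sigma(\Sigma_*)=\Sigma_*$ by continuity. Change variables so that $\Sigma_*=I$. Letting $t\to\infty$ in (23) gives $\varepsilon^\xi(I,I)\lesssim\bar\delta$. By (13), the range $q\ge1$, equivalently $s\le1$, contributes at most $C\bar\delta$ to (14).

*4) The range $s>1$.* For $j\ge0$ and $s\in(2^j,2^{j+1}]$, let $M_s$ be the MMSE matrix of the input $\mathcal N(0,\Sigma(2^{-j}I))$ at signal-to-noise ratio $s$. By Lemma 1,

$$0\preceq\mathsf E\Phi_s^X\preceq M_s\preceq\frac I{1+s}.\tag{24}$$

Apply Theorem 1 with $B=R=2^{-j}I$. By (7) and (8), the integral on the right of (15) is at most $2\delta$. By (3), the result can be written as

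$$\int_{2^j}^{2^{j+1}}\mathsf E\|\Phi_s^\xi-M_s\|^2ds\lesssim2^{-j}\bar\delta .$$

Summing over $j$,

$$\int_1^\infty\mathsf E\|\Phi_s^\xi-M_s\|^2ds\lesssim\bar\delta,\qquad\xi\in\{X,Y\}.\tag{25}$$

It remains to replace $M_s$ by $I/(1+s)$. Since $\mathsf E\Phi_1^X=I/2$, (6) gives $\int_1^\infty\mathsf E\|\Phi_s^X\|^2ds=n/2=\int_1^\infty n(1+s)^{-2}ds$. Using (24) for both inequalities,

$$\begin{aligned}\int_1^\infty\Big\|\frac I{1+s}-M_s\Big\|^2ds&\le\int_1^\infty\Big(\frac n{(1+s)^2}-\|M_s\|^2\Big)ds\\&=\int_1^\infty\big(\mathsf E\|\Phi_s^X\|^2-\|M_s\|^2\big)ds\le\int_1^\infty\mathsf E\|\Phi_s^X-M_s\|^2ds .\end{aligned}$$

Together with (25), this bounds the rest of (14). ∎

## V. From MMSE Matrices to Gaussian Mixtures

### A. Constructing the Mixture

For a Gaussian vector of covariance $\kappa I$, the map $x\mapsto x+\kappa\rho(x)$ is constant and returns the mean. We use this map to locate the centers of the mixture, and show that its value carries little information.

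**Theorem 3.** Every random vector $\xi$ with a finite second moment is a $C\mathcal D(\xi)$-near mixture, for a universal $C$.

*Proof:* We need a quantization bound with no additive constant.

**Lemma 4.** Let $T$ have a finite second moment, and let $N$ be an independent standard Gaussian vector. There is a discrete function $U_0$ of $T$ with

$$H(U_0)+\mathsf E|T-U_0|^2\lesssim I(T;T+N).$$

*Proof:* See Appendix C.

Write $\mathcal D=\mathcal D(\xi)$. By (14) there is $u\in[\frac12,1]$ with $\mathsf E\|\Gamma_u^\xi+I/(1+u)\|^2\le8\mathcal D$. Put

$$\kappa=1+u,\qquad\rho=\rho_u^\xi,\qquad J=J^\xi(u),\qquad c(x)=x+\kappa\rho(x),\qquad T=c(\xi_u).$$

By this choice of $u$ and by (13),

$$\mathsf E\|\nabla c\|^2\le32\mathcal D,\qquad\varepsilon:=\varepsilon^\xi(uI,I)\le3\mathcal D.\tag{26}$$

*1) The centers carry little information.* We apply the LSI to a posterior law, as in the proof of Efroimovich's inequality [18]. The LSI [19] states that a vector $\zeta$ with Fisher matrix $J_\zeta$ satisfies

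$$h(\zeta)\ge\tfrac n2\log(2\pi e\kappa)-\tfrac12(\kappa\operatorname{Tr}J_\zeta-n).$$

The score of $\xi_u$ given $T+N$ is $\rho+(\nabla c)N$, whose mean square is $\operatorname{Tr}J+\mathsf E\|\nabla c\|^2$. Applying the LSI conditionally and averaging,

$$\iota:=I(T;T+N)=h(\xi_u)-h(\xi_u|T+N)\le\varepsilon+\tfrac\kappa2\mathsf E\|\nabla c\|^2\le35\mathcal D.$$

By (6), the MMSE of $T$ at signal-to-noise ratio $\frac12$ is at most $4\iota$. By (6) again, there is $\beta\in[\frac12,1]$ such that $W=\sqrt\beta\,T+N$ and $\hat T=\mathsf E[T|W]$ satisfy

$$I(\xi_u;W)\le\iota,\qquad\mathsf E|T-\hat T|^2\le4\iota,\qquad\mathsf E\|\operatorname{Cov}(T|W)\|^2\le8\iota.\tag{27}$$

*2) The conditional laws are nearly Gaussian.* The Jacobian of $\hat T$ as a function of $W$ is $\sqrt\beta\operatorname{Cov}(T|W)$. Integrate by parts in $\xi_u$, with $N$ fixed. This is justified because the vector field and $\rho$ are square integrable and the divergence is integrable. By (26) and (27),

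$$|\mathsf E\rho^{\mathsf T}\hat T|=\beta\,\big|\mathsf E\operatorname{Tr}\big(\operatorname{Cov}(T|W)\nabla c\big)\big|\lesssim\mathcal D.$$

Now $\xi_u-\hat T=-\kappa\rho+(T-\hat T)$ and $\mathsf E\rho^{\mathsf T}T=\kappa\operatorname{Tr}J-n$. Therefore

$$\begin{aligned}D_0:=D\big(\xi_u\,\|\,\mathcal N(\hat T,\kappa I)\,|\,W\big)&=-h(\xi_u|W)+\tfrac n2\log(2\pi\kappa)+\tfrac1{2\kappa}\mathsf E|\xi_u-\hat T|^2\\&=I(\xi_u;W)-\varepsilon+\mathsf E\rho^{\mathsf T}\hat T+\tfrac1{2\kappa}\mathsf E|T-\hat T|^2\lesssim\mathcal D.\end{aligned}$$

*3) Discretization.* Take $U_0$ from Lemma 4. Given $W$, draw $U$ from $P_{U_0|W}$ using fresh randomness. Then $(U,W)$ has the law of $(U_0,W)$, so

$$H(U)+\mathsf E|\hat T-U|^2+\mathsf E|T-U|^2\lesssim\mathcal D.\tag{28}$$

The relative entropy from $\mathcal N(m,\kappa I)$ is at least $1/(2\kappa)$ times the squared distance between the means. Hence $\mathsf E|\mathsf E[\xi_u|W]-\hat T|^2\le2\kappa D_0$. By convexity, and by expanding $|\xi_u-U|^2$ around $\hat T$,

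$$D\big(\xi_u\|\mathcal N(U,\kappa I)|U\big)\le D\big(\xi_u\|\mathcal N(U,\kappa I)|U,W\big)\le2D_0+\tfrac1\kappa\mathsf E|\hat T-U|^2\lesssim\mathcal D.\tag{29}$$

Adding independent noise of variance $1-u$ to $\xi_u$ gives the third bound of Definition 1, by data processing.

*4) Removing the noise.* Talagrand's inequality [20] states that $W_2^2(\nu,\mathcal N(m,\kappa I))\le2\kappa D(\nu\|\mathcal N(m,\kappa I))$. Apply it to (29) for each value of $U$. This produces, from $(\xi_u,U)$ and fresh randomness, a standard Gaussian $G_0$ independent of $U$ with

$$\mathsf E|\xi_u-U-\sqrt\kappa\,G_0|^2\lesssim\mathcal D.\tag{30}$$

We finish with the martingale coupling used in [10]. Observe $s\xi$ plus a standard Brownian motion for $s\ge0$, and let $\xi_u$ be $u$ times the observation at $s_0=1/u\ge1$. The posterior mean satisfies $dm_s=\Phi_s^\xi\,d\mathsf B_s$, where $\mathsf B$ is the innovation Brownian motion [21], and $m_s\to\xi$ in $L^2$. Put

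$$G_1=\int_{s_0}^\infty\frac{d\mathsf B_s}{1+s}\sim\mathcal N\Big(0,\frac u\kappa I\Big).$$

This vector is independent of $(\xi_u,U,G_0)$, and Itô's isometry gives $\mathsf E|\xi-m_{s_0}-G_1|^2\le\mathcal D$.

The vector $G=G_0/\sqrt\kappa+G_1$ is standard Gaussian and independent of $U$. By (3), $m_{s_0}=(\xi_u+uT)/\kappa$, so

$$\xi-U-G=(\xi-m_{s_0}-G_1)+\tfrac1\kappa(\xi_u-U-\sqrt\kappa\,G_0)+\tfrac u\kappa(T-U).$$

By (28) and (30), its mean square is at most $C\mathcal D$. ∎

### B. Application: Stability of the EPI

We can now state the main result.

**Theorem 4.** There is a universal constant $C$ with the following property. Let $n\ge1$ and $\lambda\in(0,1)$, and let $X,Y\in\mathbb R^n$ be independent, with finite second moments and finite differential entropies. Then there is a matrix $0\prec\Sigma_*\preceq\operatorname{Cov}X$ such that $\Sigma_*^{-1/2}X$ and $\Sigma_*^{-1/2}Y$ are $C\bar\delta$-near mixtures. In particular, there are discrete laws $p_X,p_Y$ with

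$$H(p_\xi)\le\frac{C\delta}{\lambda(1-\lambda)},\qquad W_2^2\big(\Sigma_*^{-1/2}\xi,\;p_\xi*\gamma\big)\le\frac{C\delta}{\lambda(1-\lambda)},\qquad\xi\in\{X,Y\}.$$

*Proof:* Combine Theorems 2 and 3. ∎

**Remark 1.** If $\operatorname{Cov}X\preceq I$, the same Wasserstein bound holds in the original coordinates, for mixtures of translates of $\mathcal N(0,\Sigma_*)$. The example of [6] then shows that the discrete part cannot be removed.

**Remark 2.** There is a converse for the smoothed pair. Suppose that $\Sigma_*=I$ and that $X,Y$ are $\eta$-near mixtures, with labels $U,V$ constructed independently. Then

$$h(S_1)\le H(U)+H(V)+\tfrac n2\log(4\pi)+\tfrac14\mathsf E\operatorname{Tr}\operatorname{Cov}(S_1|U,V).$$

The third bound in Definition 1 gives

$$h(X_1)\ge\tfrac n2\log(4\pi)+\tfrac14\mathsf E\operatorname{Tr}\operatorname{Cov}(X_1|U)-\eta,$$

and likewise for $Y_1$. Hence $\delta(\Sigma_*)\le3\eta$. If $X$ and $Y$ each have i.i.d. coordinates, the path (20) can be taken scalar and independent of $n$, so $\delta$ and $\delta(\Sigma_*)$ are both proportional to $n$. For this choice of $\Sigma_*$, the linear growth of $\eta$ in $\delta$ therefore cannot be improved.

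### C. Application: Stability of the Logarithmic Sobolev Inequality

For a law $\mu$ with finite relative Fisher information $\mathcal I(\mu|\gamma)$, let $\delta_{\rm LS}(\mu)=\frac12\mathcal I(\mu|\gamma)-D(\mu\|\gamma)$.

**Theorem 5.** A vector $\xi\sim\mu$ is a $C\delta_{\rm LS}(\mu)$-near mixture, for a universal $C$. In particular, (2) holds in every dimension.

*Proof:* Finiteness of $\mathcal I(\mu|\gamma)$ implies that $\xi$ has a finite second moment, finite entropy and a finite Fisher matrix $J_\xi$. Expanding the definitions,

$$\delta_{\rm LS}(\mu)=h(\xi)-\tfrac n2\log(2\pi e)+\tfrac12(\operatorname{Tr}J_\xi-n).$$

Since $J^\xi(u)\preceq J_\xi$ and $h(\xi_u)\to h(\xi)$, we have $\lim_{u\to0}\varepsilon^\xi(uI,I)\le\delta_{\rm LS}(\mu)$. By (13) and (14), $\mathcal D(\xi)\le2\delta_{\rm LS}(\mu)$. Now apply Theorem 3. ∎

### D. Connections to Freiman–Ruzsa Theory

Theorem 4 is a continuous counterpart of the weak polynomial Freiman–Ruzsa theorem. That theorem is due to Gowers, Green, Manners and Tao [22], through a reduction to characteristic two [23]. The following statement is thus known. We include it because the path (20) proves it without finite fields.

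**Corollary 1.** Let $X,Y\in\mathbb R^n$ be i.i.d. and finitely supported, and put $d=H(X+Y)-H(X)$. There is a subspace $E$ with $\dim E\le12d$ and $H(X\bmod E)\lesssim d$.

*Proof:* If $d=0$, then $X$ is constant. Otherwise take $\lambda=\frac12$. Then $\delta(u)\to d$ as $u\to0$, so (8) holds with $d$ in place of $\delta$. Steps 1 and 2 in the proof of Theorem 2 apply unchanged.

Let $F(R)=I(X;X_R)$. By the EPI and the chain rule,

$$F(R)\le I(X,Y;X+Y+Z_{2R})\le I(Y;X+Y)+F(2R)=d+F(2R).$$

Take $R=R(t)$, and let $\sigma_i\in[0,1]$ be the eigenvalues of $R^{-1}\Sigma_t$. By (5) and Lemma 1,

$$d\ge F(R)-F(2R)\ge\frac12\sum_i\int_1^2\frac{\sigma_i\,du}{u(\sigma_i+u)}\ge\frac1{12}\operatorname{Tr}(R^{-1}\Sigma_t).$$

With (11) and (23), this gives $F(R(t))\le Cd+\frac12\sum_i\sigma_i\lesssim d$.

Let $E$ be the range of $\Sigma_*$. For any $\eta>0$ and large $t$, we have $\Sigma_*\preceq\Sigma_t\preceq R(t)\preceq\Sigma_*+\eta I$. Thus $\operatorname{Tr}((\Sigma_*+\eta I)^{-1}\Sigma_*)\le12d$, and letting $\eta\to0$ gives $\dim E\le12d$. The noise orthogonal to $E$ vanishes as $t\to\infty$, so $H(X\bmod E)\le\lim_tF(R(t))\lesssim d$. ∎

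## VI. Summary

We used the matrix "single crossing point" property to describe the near-extremizers of the EPI. The property gives a monotone path that ends where the noise covariance equals the matched Gaussian covariance. In the metric of that covariance, both summands are close to Gaussian mixtures. The entropy of the mixing law and the squared Wasserstein error are linear in the deficit and independent of the dimension. The same conversion from MMSE matrices to mixtures answers the question of Eldan, Lehec and Shenfeld.

The conclusion does not describe structure at scales much finer than $\Sigma_*$. For example, a long arithmetic progression blurred by very little noise has a bounded deficit at $\lambda=\frac12$, and the Wasserstein distance does not detect its spacing. It remains open whether a bound in relative entropy holds without smoothing, once Gaussians on lattices are admitted as components.

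## Appendix: Proofs of Lemmas

### A. Proof of Lemma 2

Nonnegativity is the Gaussian LSI [19]. For the upper bound, use the maximum entropy bound, $K\succeq R$ and $J^\xi(R)\preceq R^{-1}$:

$$\varepsilon^\xi(R,\Sigma)\le\tfrac12\log\det(I+R^{-1}\operatorname{Cov}\xi)+\tfrac12\operatorname{Tr}(R^{-1}\Sigma)\le\tfrac12\operatorname{Tr}\big(R^{-1}(\operatorname{Cov}\xi+\Sigma)\big).$$

By (5),

$$\mathsf D_R\,\varepsilon^\xi[B]=\operatorname{Tr}(BJ^\xi)-\tfrac12\operatorname{Tr}(BK^{-1})-\tfrac12\mathsf E\operatorname{Tr}(K\Gamma B\Gamma).$$

This equals the first expression in (12), because $\mathsf E\Gamma=-J^\xi$. The second expression follows directly from (11). The upper bound shows that $\varepsilon^\xi(qI,I)\to0$ as $q\to\infty$, so integrating (12) gives (13). ∎

### B. Proof of Lemma 3

Write $Y_u=\tilde Y+N$, where $N\sim\mathcal N(0,\theta\lambda uI)$ is independent of $\tilde Y=Y_{(1-\theta\lambda)u}$. Put $X'=X_u+(b/a)N$. Then $X'$ is $X$ observed at noise variance $u'=(1+\theta b^2)u$, and $S_u=aX'+b\tilde Y$. Moreover, $\tilde Y$ is independent of $(X_u,N)$.

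For a scalar random variable $f$, define the seminorm

$$[f]=\big(\mathsf E\operatorname{Var}(f\,|\,X',\tilde Y)\big)^{1/2}.$$

We have $ac_u^X+bc_u^Y=v^{\mathsf T}S_u+(\sigma+u)v^{\mathsf T}(a\rho_u^X+b\rho_u^Y)$, and $S_u$ is a function of $(X',\tilde Y)$. Therefore

$$[ac_u^X+bc_u^Y]^2\le(\sigma+u)^2\,v^{\mathsf T}\Delta(u)v=a^2b^2\theta u\,\omega(u).\tag{31}$$

Given $\tilde Y$, expand $c_u^Y(\tilde Y+N)$ in Hermite polynomials of $N$:

$$c_u^Y=\mathsf E[c_u^Y|\tilde Y]+\ell^{\mathsf T}N+w,\qquad\ell=\mathsf E[\nabla c_u^Y|\tilde Y].$$

The remainder $w$ contains only degrees two and higher, on which the Gaussian Poincaré constant is halved. Hence

$$\mathsf Ew^2\le\frac{\theta a^2u}2\,\mathsf E|\nabla c_u^Y-\ell|^2\le\frac{\theta a^2u}2\big(\psi_Y(u)-\mu_Y(u)\big).\tag{32}$$

The map $l\mapsto\mathsf E\operatorname{Var}(ac_u^X+b\,l^{\mathsf T}N\,|\,X')$ is convex, and $\ell$ is a function of $\tilde Y$. By independence, Jensen's inequality and the triangle inequality,

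$$[ac_u^X+b\,\ell^{\mathsf T}N]\ge[ac_u^X+b(\mathsf E\ell)^{\mathsf T}N]\ge a[c_u^X]-ab\sqrt{\theta u\,\mu_Y(u)}.\tag{33}$$

Next, $\mathsf E[\rho_u^X|X']=\rho_{u'}^X(X')$ by the score identity of [2], and $\mathsf E[X_u|X']=X'+(u'-u)\rho_{u'}^X(X')$ by (3). Thus $\mathsf E[c_u^X|X']=c_{u'}^X(X')$. By (17),

$$[c_u^X]^2=\int_u^{u'}\psi_X(q)\,dq=\theta b^2u\,\bar\psi_X(u).\tag{34}$$

Finally, $[ac_u^X+b\,\ell^{\mathsf T}N]\le[ac_u^X+bc_u^Y]+b(\mathsf Ew^2)^{1/2}$. Substituting (31)–(34) and dividing by $ab\sqrt{\theta u}$ gives (18). The argument never used that $\Sigma$ is matched to $X$, so it also applies with the two inputs exchanged. ∎

### C. Proof of Lemma 4

Let $\iota=I(T;T+N)$. If $\iota=0$, then $T$ is constant, so assume $\iota>0$.

We use the strong functional representation lemma of Li and El Gamal [24]. It states that if $I(T;T')<\infty$, then $T'$ can be represented as a function of $(T,\Xi)$, with $\Xi$ independent of $T$ and

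$$H(T'|\Xi)\le I(T;T')+\log_2\big(I(T;T')+1\big)+4,$$

all measured in bits. In nats, the right side is at most $3I(T;T')+3$. Take $T'=\mathsf E[T|T+N]$, for which $\mathsf E|T-T'|^2\le2\iota$ by (6). Fixing a suitable value of $\Xi$ gives a discrete function $U_0$ of $T$ with

$$H(U_0)+\mathsf E|T-U_0|^2\le5\iota+3.\tag{35}$$

This proves the lemma when $\iota\ge e^{-10}$.

Now let $L=\log(1/\iota)>10$. Let $f$ be the density of $T+N$, let $\varphi_x$ be the density of $\mathcal N(x,I)$, and put $d(x)=D(\varphi_x\|f)$. Since $\mathsf Ed(T)=\iota$, we may translate so that $d(0)\le\iota$. We use the standard relations

$$d(x)\ge-2\log\int\sqrt{\varphi_xf}\ \ge\ \|\sqrt{\varphi_x}-\sqrt f\|_{L^2}^2,\qquad\int\sqrt{\varphi_x\varphi_0}=e^{-|x|^2/8}.$$

If $|x|^2\le16$, the triangle inequality in $L^2$ gives

$$|x|^2/10\le2\big(1-e^{-|x|^2/8}\big)\le2d(x)+2\iota .$$

If $|x|^2>16$, put $m=\min(|x|^2/4,L)\ge4$. Then

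$$\int\sqrt{\varphi_xf}\le e^{-|x|^2/8}+\sqrt\iota\le2e^{-m/2},$$

so $d(x)\ge m-2\log2\ge m/2$. In both cases $\min(|x|^2,4L)\le20(d(x)+\iota)$. Therefore

$$\mathsf E\min(|T|^2,4L)\le40\iota.\tag{36}$$

By (36), the event $A=\{|T|^2>4L\}$ has probability $p\le10\iota/L$. Its indicator has entropy at most $p\log(e/p)\le20\iota$.

Set $U_0=0$ outside $A$. On $A$, apply (35) to the conditional law of $T$. The mutual information $\iota_A$ of that law satisfies $p\,\iota_A\le\iota$, by concavity of mutual information in the input law. Altogether,

$$H(U_0)+\mathsf E|T-U_0|^2\le20\iota+40\iota+p(5\iota_A+3)\le68\iota.\qquad∎$$
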